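# Near-critical scaling limit for the metric Gaussian free field in low dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the excursion sets of the Gaussian free field on the metric graph of $\mathbb Z^d$, $d=3,4,5$, as the height runs through the critical window. We prove that the clusters at different heights converge jointly, together with the field and with the way they merge. The heights may vary in space. The limit is invariant under isometries and covariant under dilations. At the critical height alone, convergence of the clusters is due to Cai and Ding. Our passage to the whole window uses neither pivotal measures nor multi-arm estimates.

## 1 Introduction

The excursion sets of the Gaussian free field on a metric graph, introduced by Lupu [13], are among the few percolation models that can be analysed at criticality in dimensions three to five. Fix $d\in\{3,4,5\}$ and let $\nu=d-2$. The critical height is $0$, and the critical window at scale $n$ has width $n^{-\nu/2}$, see [7]. The critical one-arm probability is of order $R^{-\nu/2}$, by [8] for $d=3$ and by [2]. Cai and Ding [4] recently proved that the critical clusters have a conformally invariant scaling limit. Here we take the scaling limit of the phase transition itself, that is, of the process in which large clusters merge as the height is lowered.

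Let $\varphi$ be the Gaussian free field on the metric graph $\widetilde{\mathbb Z}^d\subset\mathbb R^d$ with unit conductances. For real $n\ge1$ let $\mathbb L_n=n^{-1}\mathbb Z^d$, $\widetilde{\mathbb L}_n=n^{-1}\widetilde{\mathbb Z}^d$ and
$$\varphi_n(x)=n^{\nu/2}\varphi(nx),\qquad \Phi_n=n^{-d}\sum_{x\in\mathbb L_n}\varphi_n(x)\,\delta_x .$$
Then $\Phi_n$ converges in law in $H^{-d}_{\rm loc}$ to the continuum free field $\Phi$.

A *cluster* of an open subset of $\widetilde{\mathbb L}_n$ is the closure of one of its connected components. Let $\mathbb K^*$ be the space of compact subsets of $\mathbb R^d$ of positive diameter, with the Hausdorff distance. It is locally compact, and point measures on it carry the vague topology. For $a\in\mathbb R$, let $\mathscr C^a_n$ be the sum of $\delta_C$ over the bounded clusters $C$ of $\{\varphi_n>a\}$. Let $\mathscr I_n^a$ be the unbounded cluster, which is empty when $a\geq 0$, viewed as a closed set with the Fell topology.

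**Theorem 1.1.** *For all $a_1>\dots>a_m$, the family*
$$\big(\Phi_n,\ (\mathscr C_n^{a_j},\mathscr I_n^{a_j})_{1\le j\le m}\big)$$
*converges in law as $n\to\infty$. The limit is invariant under isometries of $\mathbb R^d$. The dilation by $\lambda>0$ maps the limiting clusters at heights $(a_j)$ to those at heights $(\lambda^{-\nu/2}a_j)$, in law.*

We briefly compare this with earlier work. The convergence of $\mathscr C^0_n$ is the main result of [4]; see also [9] for tightness and the dimension of the limiting clusters. Once that convergence is made joint with the field, the Cameron–Martin formula handles any *single* height. It says nothing about two heights. Distinct macroscopic clusters can come within microscopic distance of each other in many places [3], so a single edge, invisible in the limit, may decide whether they merge.

For planar Bernoulli percolation, Garban, Pete and Schramm [11, 12] overcame this difficulty by constructing the scaling limit of the counting measure on pivotal points. The corresponding construction for the present model is left open in [4]. For the planar metric free field the difficulty is absent, because the limiting sets are functions of the continuum field [1]. To our knowledge, Theorem 1.1 is the first scaling limit of a full critical window for a percolation model on a three-dimensional lattice.

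We prove a stronger statement, in which heights depend on the position and the merging is recorded explicitly. Functions on $\mathbb R^d$ are transferred to $\widetilde{\mathbb L}_n$ by linear interpolation of their values on $\mathbb L_n$. For $f\in C_c^\infty(\mathbb R^d)$, an *$f$-cluster* is a cluster of $\{\varphi_n>f\}$. These are a.s. bounded and pairwise disjoint. Given $f_1\ge\dots\ge f_m$, a *branch* is a sequence $C_i\subset C_{i+1}\subset\dots\subset C_m$, with $1\le i\le m$, in which $C_j$ is an $f_j$-cluster. Let $\mathscr B_n$ be the sum of the Dirac masses at all branches, a point measure on $\bigsqcup_i(\mathbb K^*)^{m-i+1}$.

**Theorem 1.2.** *For all $f_1\ge\dots\ge f_m$ in $C_c^\infty(\mathbb R^d)$, the pair $(\Phi_n,\mathscr B_n)$ converges in law as $n\to\infty$.*

The proof has three steps. Suppose that a set $K$ has been explored.

1. If the field on $\partial K$ is below a given height, the clusters above that height are built at a positive distance from $K$. Their limiting law is then determined by $K$ and $\Phi$.
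2. If the field on $\partial K$ is above that height, some clusters attach to $K$, possibly through single edges. An exact identity, (3.5) below, recovers the law of their union from the clusters of the *opposite* sign, to which the first step applies.
3. The union does not reveal which of several given clusters have merged. But every merging pattern except "all have merged" splits into smaller problems, and that last pattern follows by subtraction.

The next two deductions use facts (F2), (F3) and Lemma 2.2 from Section 2.

*Proof of Theorem 1.1.* Take $f_j=a_j\chi$, where $0\le\chi\le1$ is smooth, compactly supported, and equal to $1$ on the ball $B(R+1)$. The $f_j$-clusters contained in $B(R)$ are exactly the clusters of $\{\varphi_n>a_j\}$ contained in $B(R)$. We may project branches onto their first entry, since the later entries have tight diameters by Lemma 2.2(ii). As $R$ is arbitrary, $\Phi_n$ and the $\mathscr C_n^{a_j}$ converge jointly.

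For $r<R$, consider the union of the $f_j$-clusters that meet $B(r)$ and are not contained in $B(R)$. For all but countably many $r$ and $R$, it converges jointly with the previous variables. It agrees with $\mathscr I^{a_j}_n$ on $B(r)$ unless a bounded cluster of $\{\varphi_n>a_j\}$ joins $B(r)$ to $\partial B(R)$. By (F2) and (F3), this has probability at most $C(r/R)^{\nu/2}$. Let $R\to\infty$ and then $r\to\infty$.

Covariance under dilations follows from $\lambda\{\varphi_n>a\}=\{\varphi_{n/\lambda}>\lambda^{-\nu/2}a\}$. Finally, let $T$ be an isometry. The proof of Theorem 1.2 uses the position of the lattice only through (F5) and the invariance principle, whose limits are $T$-invariant. It therefore applies to a sequence of lattices alternating between $\mathbb L_n$ and $T\mathbb L_n$, so the two limits agree. ∎

One consequence is that the heights at which different regions become connected have a joint limit.

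**Corollary 1.3.** *Let $x_1,\dots,x_k\in\mathbb R^d$ be distinct, and let $H_n^{ij}$ be the supremum of the $a$ such that $B(x_i,r)$ and $B(x_j,r)$ are connected in $\{\varphi_n>a\}$. For all but countably many $r\in(0,\frac12\min_{i\neq j}|x_i-x_j|)$, the vector $(H^{ij}_n)_{i<j}$ converges in law to an a.s. finite limit.*

*Proof.* Tightness follows from Lemma 2.2(iv) and (F2). Up to a null event, $H_n^{ij}>a$ means that $\mathscr I^a_n$ or an atom of $\mathscr C^a_n$ meets both balls. Such atoms have tight diameters by (F2) and (F3). Outside a countable set of radii, these events are continuity sets of the limit in Theorem 1.1 for all rational $a$. Hence the joint distribution functions converge at all rational points. ∎

We do not obtain convergence of the paths of the associated minimal spanning tree. Nor do we address the conjecture [5] that the discrete free field lies in the same universality class.

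## 2 Critical clusters and the continuum field

In this section we couple the limit of [4] with $\Phi$ and prove a locality property. We write $K^\eta$ for the closed $\eta$-neighbourhood of $K$, $|K|$ for its Lebesgue measure, and $\mathrm{cap}_n(K)=n^{-\nu}\mathrm{cap}(nK)$. The diffusion $X$ on $\widetilde{\mathbb L}_n$ has law $P_x$. For open $V\subset\widetilde{\mathbb L}_n$ with finite boundary, $\varphi^V_n$ is the free field vanishing outside $V$, and $g_n^V$ is its covariance. We write $g_n$ when $V=\widetilde{\mathbb L}_n$. A *sign cluster* of a function is a cluster of the set where it is non-zero. Limits are taken along an arbitrary sequence $n\to\infty$, and $n$ is always assumed large.

We use the following known facts.

**(F1)** [13] The field $(\varphi_n^V)^2/2$ is the occupation field of the loops of a critical loop soup that stay in $V$, and sign clusters are loop clusters. Given $|\varphi^V_n|$, their signs are independent and uniform. In particular,
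$$\mathbb E\big[|\varphi_n^V(x)\varphi_n^V(y)|\,;\ x,y\text{ in the same sign cluster}\big]=g^V_n(x,y).\tag{2.1}$$

**(F2)** [13] The bounded clusters of $\{\varphi_n>a\}$ are distributed as the clusters of $\{\varphi_n>0\}$ that avoid an independent random interlacement. This interlacement avoids a set $C$ with probability $\exp(-a^2\mathrm{cap}_n(C)/2)$. An unbounded cluster exists only for $a<0$. It is then unique and, in this coupling, contains the interlacement.

**(F3)** [2, Theorem 1.2] For $1/n\le r\le R$, a sign cluster of $\varphi_n$ joins $B(x,r)$ to $\partial B(x,R)$ with probability at most $C(r/R)^{\nu/2}$.

**(F4)** [9, Theorem 1.1] Call a cube $Q$ of side $\rho$ *$s$-good* if every component of $\{\varphi_n\neq0\}\cap Q$ of diameter at least $\rho/8$ has $\mathrm{cap}_n\ge(s\rho)^\nu$ and at least $(s\rho n)^{d-\nu/2}$ vertices. If $s\le c$ and $n\rho\ge C/s$, then $Q$ is $s$-good with probability at least $1-Cs^c$.

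**(F5)** [4, Theorem 1.1] The point measure $\mathscr S_n$ on $\mathbb K^*$ of all sign clusters of $\varphi_n$ converges in law, and the limit is conformally invariant.

We also use the Cameron–Martin formula. For $f\in C_c^\infty$, the law of $\varphi_n+f$ has density
$$\exp\Big(-\Phi_n(\Delta f)-\tfrac12\int|\nabla f|^2\Big)+o(1)\tag{2.2}$$
with respect to that of $\varphi_n$. The density is bounded, and the error tends to $0$, in every $L^p$.

The *mass* of a sign cluster $C$ of $\varphi_n-f$ is the measure
$$\mu_C=n^{-d}\sum_{x\in C\cap\mathbb L_n}|\varphi_n(x)-f(x)|\,\delta_x .$$
Let $\mathscr M_n^f$ be the sum of $\delta_{(C,\mu_C)}$ over all $f$-clusters. We view it as a point measure on $\mathbb K^*$ marked by finite measures, with the weak topology on the marks.

**Proposition 2.1.** *For every $f\in C_c^\infty$, the pair $(\Phi_n,\mathscr M^f_n)$ converges in law.*

The proof needs some a priori estimates, which we prove after the proposition. Call a compact set $K$ *$(\eta,\varepsilon)$-regular* if $K\subset B(1/\eta)$, $|K^\eta|\le\varepsilon$, and
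$$P_z\big(X\text{ leaves }B(z,\varepsilon)\text{ before hitting }K\big)\le\varepsilon\quad\text{for all }z\in K^\eta\cap\widetilde{\mathbb L}_n .$$
For such $K$ and $z$, and $\varepsilon\le1$, the strong Markov property gives
$$n^{-d}\sum_{y\in B(R)\cap\mathbb L_n}g_n^{K^c}(z,y)\le C(R)\,\varepsilon.\tag{2.3}$$

**Lemma 2.2.** *Fix $f\in C_c^\infty$ and $r,R>0$. Let $\mathcal S$ be the set of sign clusters of $\varphi_n-f$ that have diameter at least $r$ and meet $B(R)$.*

(i) *The cardinality of $\mathcal S$ has an exponential moment that is bounded in $n$.*

(ii) *Let $\varepsilon>0$. With probability tending to $1$ as $n\to\infty$ and then $\eta\to0$, every $C\in\mathcal S$ is $(\eta,\varepsilon)$-regular, has $\mathrm{cap}_n(C)\ge\eta$, and satisfies $\mu_C(B(x,\varepsilon))\ge\eta$ for all $x\in C$.*

(iii) *For $f=0$, the sum of $\mu_C(B(R))^2$ over all sign clusters has mean at most $C(R)$. Clusters of diameter at most $r$ contribute at most $C(R)r^2$ to this mean.*

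(iv) *The probability that a cluster of $\{\varphi_n>M\}$ has diameter at least $r$ and meets $B(R)$ tends to $0$ as $n\to\infty$ and then $M\to\infty$.*

*Remark 2.3.* By (i)–(iii), the marked point measure of any subfamily of the sign clusters of $\varphi_n$ is tight. In every limit point, $C=\operatorname{supp}\mu$ for each atom $(C,\mu)$, so only the masses need to be identified.

Call $t$ a *test functional* if $t(\mu)=\tau(\mu(g_1),\dots,\mu(g_k))$, where the $g_j\ge0$ are in $C_c^\infty$ and $\tau\ge0$ is bounded, Lipschitz and zero near the origin. By (ii) and (iii), the sums $\sum_Ct(\mu_C)$ pass to the limit. A limit point is thus determined by the limits of the Laplace transforms of these sums, also jointly with other variables.

*Proof of Proposition 2.1.* By (2.2) we may take $f=0$.

*Step 1: $(\Phi_n,\mathscr S_n)$ converges.* We use that weighting by the field amounts to adding independent paths, an idea also central to [15]. Measure the time of $X$ by its local time on $\mathbb L_n$, normalised so that it spends mean time $n^{-d}g_n(x,y)$ at $y$. For non-negative $g,g'\in C_c^\infty$, define a finite measure on compact sets by
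$$\int F\,d\Gamma_n^{g,g'}=n^{-d}\sum_{x\in\mathbb L_n}g(x)\,E_x\int_0^\infty g'(X_t)\,F(X[0,t])\,dt .$$
It converges weakly by the invariance principle.

Let $\mathscr S\vee\gamma$ be obtained from a family $\mathscr S$ by replacing the members that meet $\gamma$ with their union with $\gamma$. Dynkin's isomorphism [10] holds on the metric graph, by subdividing edges and using continuity. For bounded $T$ it gives
$$\mathbb E\Big[T(\mathscr S_n)\prod_{j=1}^{2l}\Phi_n(g_j)\Big]=\sum_{\text{pairings}}\int\mathbb E\big[T(\mathscr S_n\vee\gamma_1\vee\dots\vee\gamma_l)\big]\prod_{\text{pairs }\{i,j\}}d\Gamma_n^{g_i,g_j},\tag{2.4}$$
with one path for each pair.

We show that each term converges for continuous $T$, adding the paths one at a time. By (2.4) itself, the law of the family obtained from the first few paths is dominated by that of $\mathscr S_n$ times a density bounded in $L^2$. So this family has a tight number of large members and satisfies Lemma 2.2(ii).

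Now add a path $\gamma$. Members of diameter below $r$ change the merged set by at most $r$. The only other obstacle to continuity is a large member $C$ that is close to $\gamma$ without meeting it. If $C$ is $(\eta,\varepsilon)$-regular, the paths that enter $C^\eta$ and miss $C$ have $\Gamma_n$-measure $O(\varepsilon)$, by (2.3). Hence the new family converges.

The odd moments vanish by symmetry. Summing the exponential series, $\mathbb E[T(\mathscr S_n)e^{i\Phi_n(g)}]$ converges for all $g\in C_c^\infty$.

*Step 2: signs and masses.* Let $\chi_C^\eta$ be the convolution of $1\wedge(3-\operatorname{dist}(\cdot,C)/\eta)_+$ with a mollifier supported in $B(\eta)$. It equals $1$ on $C$ and vanishes off $C^{4\eta}$. Let $\sigma_C$ be the sign of $C$.

Given a sign cluster $C$ and the field on it, the field outside is $\varphi_n^{C^c}$. So
$$\Phi_n(g\chi^\eta_C)-\sigma_C\mu_C(g)$$
is conditionally centred, with variance at most a constant times $|C^{5\eta}|\wedge1$. Apply this to each $C\in\mathcal S$, explored from its lexicographically first vertex. By Lemma 2.2(i) and (ii), all these differences tend to $0$ in probability as $n\to\infty$ and then $\eta\to0$.

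The quantity $\Phi(g\chi_C^\eta)$ is continuous in $(\Phi,C)$. So in every limit point, $\sigma_C\mu_C(g)$ is the limit in probability of $\Phi(g\chi^\eta_C)$. Together with Step 1 and Remark 2.3, this identifies the limit. ∎

*Proof of Lemma 2.2.* By (2.2) and the Cauchy–Schwarz inequality we may take $f=0$.

(i) By (F3), choose $\rho$ so that $B(x,\rho)$ is joined to $\partial B(x,r/3)$ with probability at most $1/2$. Explore the sign clusters of the vertices of $B(x,\rho)$ one at a time. By (F1), the unexplored loops are always dominated by a fresh soup. So the number of crossing clusters is dominated by a geometric variable. Cover $B(R+1)$ by finitely many such balls and use Hölder's inequality.

(ii) By (F3), the clusters of $\mathcal S$ lie in a large ball $B(R')$ with high probability. Also by (F3), the $\eta$-neighbourhood of their union has mean volume $O(\eta^{\nu/2})$ inside $B(R'+1)$.

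Cover $B(R')$ by the central halves of finitely many cubes of side $c(r\wedge\varepsilon)$. For small $s$, all of them are $s$-good with high probability. This gives the capacity bound. It also gives at least $s'n^{d-\nu/2}$ vertices in each $C\cap B(x,\varepsilon)$, for some $s'>0$.

Given $\varphi_n(y)$, the probability that $y$ lies in a large positive cluster is increasing in $\varphi_n(y)$. So by (F3), the clusters of $\mathcal S$ contain on average $O(\kappa n^{d-\nu/2})$ vertices $y\in B(R')$ with $|\varphi_n(y)|\le\kappa n^{\nu/2}$. For small $\kappa$ we get $\mu_C(B(x,\varepsilon))\ge\kappa s'/2$ for all $C$ and $x$, with high probability.

It remains to bound the escape probability. Fix a vertex $y$. Let $\rho_j=10^j\eta$ and $A_j=\{x:\rho_j\le|x-y|\le3\rho_j\}$ for $1\le j\le J$, where $J$ is maximal with $20\rho_J\le r\wedge\varepsilon$. Cover the sphere of radius $2\rho_j$ about $y$ by the central halves of boundedly many cubes of side $c\rho_j$, well inside $A_j$. Let $E_j$ be the event that one of these cubes is not $s$-good. We claim that, for some $p=p(d)$ and every set $I$ of indices,
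$$\mathbb P\Big(\bigcap_{j\in I}E_j\Big)\le\prod_{j\in I}\mathbb P(E_j)^{1/p}.\tag{2.5}$$

Let $\mathcal E$ be the Dirichlet form of $\varphi_n$. Choose cutoffs $\chi_j$ with disjoint supports, equal to $1$ on $A_j$ and with gradient $O(1/\rho_j)$. The discrete Hardy inequality gives $\sum_j\mathcal E(\chi_ju)\le p\,\mathcal E(u)$ for finitely supported $u$. If $\ell_j$ is a linear functional of the values on $A_j\cap\mathbb L_n$, then
$$\sum_j\ell_j(u)=\sum_j\ell_j(\chi_ju)\le\Big(\sum_j\operatorname{Var}\ell_j(\varphi_n)\Big)^{1/2}\big(p\,\mathcal E(u)\big)^{1/2}.$$
Taking the supremum over $\mathcal E(u)\le1$ yields $\operatorname{Var}\sum_j\ell_j(\varphi_n)\le p\sum_j\operatorname{Var}\ell_j(\varphi_n)$.

Under this condition on jointly Gaussian vectors, [6, Theorem 1] states that $\mathbb E\prod_jF_j\le\prod_j\|F_j\|_p$ whenever $F_j\ge0$ is a function of the $j$-th vector. The events $E_j$ are independent given the values on $\mathbb L_n$, so (2.5) follows.

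By (F4) and (2.5), more than half of the $E_j$ occur with probability at most $2^J(Cs^c)^{J/2p}$. For $s$ small this is $O(\eta^{d+1})$. So with high probability it happens for no $y$ in an $\eta$-net of $B(R'+1)$.

Let $C\in\mathcal S$, $z\in C^\eta$, and let $y$ be a net point within distance $\eta$ of $z$. The cluster $C$ crosses every $A_j$. If $E_j$ fails, then $\mathrm{cap}_n(C\cap A_j)\ge c(s\rho_j)^\nu$. After reaching $A_j$, the diffusion then hits $C$ before leaving $B(y,5\rho_j)$ with probability at least $cs^\nu$. The escape probability is therefore at most $(1-cs^\nu)^{J/2}$, which tends to $0$ with $\eta$.

(iii) Sum (2.1) over $x,y\in B(R)$, restricting to $|x-y|\le r$ for the second bound.

(iv) This follows from (F2), (i) and the capacity bound in (ii). ∎

The last result of this section says that distant regions are asymptotically independent given $\Phi$. It is in the spirit of the theory of local sets [14].

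For $(Z_n)$ bounded in $L^2$ and $z\in L^2(\sigma(\Phi))$, write $Z_n\rightharpoonup z$ if
$$\mathbb E[Z_ne^{i\Phi_n(g)}]\to\mathbb E[ze^{i\Phi(g)}]\quad\text{for all }g\in C_c^\infty .$$
Every bounded sequence has a subsequence that converges in this sense: take a joint limit $(Z,\Phi)$ in law and put $z=\mathbb E[Z\mid\Phi]$. In particular $\|z\|_2\le\liminf\|Z_n\|_2$.

**Lemma 2.4.** *Let $U$ be the interior of a finite union of closed dyadic cubes, and let $L\subset U$ be compact. Let $Z_n$ be a function of $\varphi_n|_L$ with $|Z_n|\le1$, and let $W_n$ be a function of $\varphi_n|_{U^c}$. If $Z_n\rightharpoonup z$ and $W_n\rightharpoonup w$, then $Z_nW_n\rightharpoonup zw$.*

*Proof.* Write $\varphi_n=\varphi_n^U+h_n$, where $h_n$ is the harmonic extension of $\varphi_n|_{U^c}$ and $\varphi_n^U$ is independent of $\varphi_n|_{U^c}$. Since $U$ satisfies an exterior cone condition, the covariances converge. So the pair converges to the Markov decomposition $\Phi=\Phi^U+h$.

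Let $L'\subset U$ be a compact neighbourhood of $L$. The variance of $h_n$ is locally bounded in $U$. By the gradient estimate for harmonic functions, the multilinear interpolation of $h_n$ is tight in $C(L')$.

Fix $g$. For $u$ harmonic in $U$, set
$$\zeta_n(u)=\mathbb E\big[Z_n(\varphi_n^U+u)\,e^{i\Phi_n^U(g)}\big].$$
Let $\chi$ be a cutoff that equals $1$ near $L$ and is supported in the interior of $L'$. The function $\chi(u-u')$ has energy at most $C\sup_{L'}|u-u'|^2$. Shifting $\varphi_n^U$ by it shows that $|\zeta_n(u)-\zeta_n(u')|\le C\sup_{L'}|u-u'|$. Thus the $\zeta_n$ extend to uniformly bounded, uniformly Lipschitz functions on $C(L')$.

Pass to a subsequence along which $\zeta_n\to\zeta$ uniformly on compact sets and $(Z_n,W_n,\Phi_n^U,h_n)$ converges in law to $(Z,W,\Phi^U,h)$. Then
$$\mathbb E[Ze^{i\Phi^U(g)}\mid W,h]=\zeta(h).$$
Moreover $(W,h)$ is independent of $\Phi^U$, so $w=\mathbb E[W\mid\Phi]=\mathbb E[W\mid h]$. Therefore
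$$\mathbb E[ZWe^{i\Phi(g)}]=\mathbb E[\zeta(h)e^{ih(g)}W]=\mathbb E[\zeta(h)e^{ih(g)}w]=\mathbb E[Zwe^{i\Phi(g)}]=\mathbb E[zwe^{i\Phi(g)}].$$
The right-hand side does not depend on the subsequence. ∎

## 3 Proof of Theorem 1.2

A random compact set $K\subset\widetilde{\mathbb L}_n$ with finitely many components is *optional* if, for every open $O$, the event $\{K\subset O\}$ is determined by $\varphi_n|_O$. The σ-field $\mathcal F_K$ consists of the events $E$ such that $E\cap\{K\subset O\}$ has the same property. The strong Markov property [13, Section 3] states that, given $\mathcal F_K$, the field off $K$ is $\varphi_n^{K^c}$ plus the harmonic extension of its values on the finite set $\partial K$.

An *exploration* $\mathbf E$ consists, for each $n$, of a countable family $(Y_\iota,w_\iota)_\iota$ with the following properties.

- $Y_\iota$ is a tuple of compact sets, of fixed length, whose union $K_\iota$ is optional.
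- $Y_\iota$ and the weight $w_\iota\ge0$ are $\mathcal F_{K_\iota}$-measurable.
- $\sum_\iota w_\iota$ is bounded in every $L^p$, uniformly in $n$.
- When $w_\iota>0$, the values of $\varphi_n$ on $\partial K_\iota$ are bounded by a fixed constant.

It defines finite measures $\mathbb Q_n[\,\cdot\,]=\mathbb E[\sum_\iota w_\iota\,\cdot\,]$, under which we drop the index $\iota$. Events $E$ of the field satisfy $\mathbb Q_n(E)\le C\,\mathbb P(E)^{1/2}$, so the tightness and regularity statements of Section 2 also hold under $\mathbb Q_n$.

We call $\mathbf E$ *convergent* if the law of $(\Phi_n,Y)$ under $\mathbb Q_n$ converges weakly and, for every $\varepsilon>0$,
$$\lim_{\eta\to0}\limsup_{n\to\infty}\mathbb Q_n\big(K\text{ is not }(\eta,\varepsilon)\text{-regular}\big)=0.\tag{3.1}$$
The empty exploration, with one index, $K=\emptyset$ and $w=1$, is convergent.

**Proposition 3.1.** *Let $\mathbf E$ be a convergent exploration and let $f\in C_c^\infty$.*

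(a) *Suppose that $\varphi_n\le f$ on $\partial K$. Let $\mathscr M_n^{f,K}$ be the sum of $\delta_{(C,\mu_C)}$ over the $f$-clusters disjoint from $K$. Then $(\Phi_n,Y,\mathscr M^{f,K}_n)$ converges in law under $\mathbb Q_n$.*

(b) *Suppose that the entries of $Y$ fall into two fixed groups, with disjoint unions $K^0$ and $K^1$, such that $\varphi_n=f$ on $\partial K^0$ and $\varphi_n\ge f$ on $\partial K^1$. Let $A$ be the union of $K^1$ and all $f$-clusters that meet $K^1$. Then appending $A$ to $Y$ gives a convergent exploration, and $\varphi_n=f$ on $\partial(K\cup A)$.*

*The same statements hold with the inequalities reversed and with clusters of $\{\varphi_n<f\}$.*

If $\varphi_n\le f$ at a point of $\partial K$, then a.s. no component of $\{\varphi_n>f\}\setminus K$ is adjacent to that point, because the field leaves it like a Brownian motion. So in (a), every $f$-cluster is contained in $K$ or disjoint from it. In (b), $A$ is disjoint from $K^0$. The set $A$ is a first passage set in the sense of [1].

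We first deduce the theorem from Proposition 3.1.

*Proof of Theorem 1.2.* A *forest of height $k\le m$* is a finite set $\mathsf F$ of nodes, each with a level in $\{1,\dots,k\}$. Every node of level $j<k$ has one parent, of level $j+1$. The nodes of level $k$ are the *roots*, and a forest with one root is a *tree*. Each childless node $v$ carries a function $\omega_v\ge0$ in $C_c(\mathbb K^*)$.

An *embedding of $\mathsf F$ outside $K$* assigns to each node $v$ of level $j$ an $f_j$-cluster $C_v$ disjoint from $K$. Distinct nodes of the same level receive distinct clusters, and $C_v$ is contained in the cluster of the parent of $v$.

Given an exploration $\mathbf E$, define $\mathbf E*\mathsf F$ by summing over all embeddings outside $K$, appending $(C_v)$ to $Y$, and multiplying the weight by $\prod_v\omega_v(C_v)$. Formally, we index each cluster by its lexicographically first vertex, and give weight zero to indices that do not describe an embedding. An embedding is determined by the clusters of its childless nodes. So Lemma 2.2 shows that $\mathbf E*\mathsf F$ is an exploration, and that it inherits (3.1).

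We claim:

$(\ast)$ *If $\mathbf E$ is convergent, $\varphi_n\le f_k$ on $\partial K$, and $\mathsf F$ has height $k$, then $\mathbf E*\mathsf F$ is convergent.*

We use induction on $k$ and, for fixed $k$, on the largest number $p$ of children of a root.

Suppose $\mathsf F$ consists of trees $\mathsf T_1,\dots,\mathsf T_q$. Distinct $f_k$-clusters are disjoint, so
$$\mathbf E*\mathsf F=(\cdots(\mathbf E*\mathsf T_1)*\cdots)*\mathsf T_q .$$
Each intermediate exploration has $\varphi_n\le f_k$ on its boundary. It therefore suffices to treat one tree $\mathsf T$ whose root has $p$ children. We may assume $(\ast)$ for all forests of height $k-1$, and for all forests of height $k$ whose roots have fewer than $p$ children.

If $p=0$, which is always the case when $k=1$, the claim follows from Proposition 3.1(a) and uniform integrability.

Let $p\ge1$. By Proposition 3.1(b) with reversed signs, $K^0=\emptyset$ and $K^1=K$, we may add to $K$ the clusters of $\{\varphi_n<f_k\}$ that meet it. This does not change the embeddings. So we may assume that $\varphi_n=f_k$ on $\partial K$.

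Remove the root of $\mathsf T$. This leaves a forest $\mathsf F'$ of height $k-1$ with roots $v_1,\dots,v_p$. Since $f_k\le f_{k-1}$, the exploration $\mathbf E*\mathsf F'$ is convergent. Apply Proposition 3.1(b) to it, with
$$f=f_k,\qquad K^0=K,\qquad K^1=C_{v_1}\cup\dots\cup C_{v_p}.$$
The resulting set $A$ is the union of the $f_k$-clusters that contain the $C_{v_i}$. We conclude that the law $\Lambda_n$ of $(\Phi_n,Y,(C_v)_{v\in\mathsf F'},A)$ converges.

For a partition $\pi$ of $\{v_1,\dots,v_p\}$, let $\mathsf F_\pi$ be the forest of height $k$ obtained by giving each block its own parent. Every embedding of $\mathsf F'$ outside $K$ extends uniquely to an embedding of $\mathsf F_\pi$, for exactly one $\pi$. Let $\Lambda_n^\pi$ be the law of the field and the data of $\mathbf E*\mathsf F_\pi$, with the root clusters replaced by their union. Then $\Lambda_n=\sum_\pi\Lambda_n^\pi$. Writing $\hat\pi$ for the partition with one block,
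$$\Lambda_n^{\hat\pi}=\Lambda_n-\sum_{\pi\neq\hat\pi}\Lambda_n^\pi .\tag{3.2}$$
For $\pi\ne\hat\pi$, every root of $\mathsf F_\pi$ has fewer than $p$ children. Taking unions is continuous, so these $\Lambda_n^\pi$ converge by induction. By (3.2), so does $\Lambda^{\hat\pi}_n$, which is the law associated with $\mathbf E*\mathsf T$. This proves $(\ast)$.

Now let $F$ be a continuous, compactly supported function of a branch. Expand $\mathscr B_n(F)^l$ as a sum over $l$-tuples of branches, and sort the tuples according to which of their clusters coincide. This writes
$$\mathbb E\big[e^{i\Phi_n(g)}\mathscr B_n(F)^l\big]$$
as a finite sum of integrals of bounded continuous functions under explorations $\mathbf E*\mathsf F$, with $\mathbf E$ empty. By $(\ast)$ all these moments converge. By Lemma 2.2(i), $\mathscr B_n(F)$ has an exponential moment bounded in $n$. Hence $(\Phi_n(g),\mathscr B_n(F))$ converges in law for all $g$ and $F$, which proves the theorem. ∎

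It remains to prove Proposition 3.1. By (2.2), an exploration stays convergent when $\mathbb P$ is replaced by the law under which $\varphi_n-f$ is a free field, and the conclusions transfer back in the same way. So we take $f=0$. The versions with reversed signs follow by symmetry.

The next lemma shows that the clusters in part (a) do not need the vicinity of $K$ to hold together. For a ball $B$ and an open set $O$ with finite boundary in $\widetilde{\mathbb L}_n$, let
$$D(O)=n^{-2d}\sum_{x,y}\varphi_n(x)\varphi_n(y).$$
The sum runs over the vertices $x,y\in B$ that lie in the same $0$-cluster disjoint from $K$ but are not connected in $\{\varphi_n>0\}\cap O$.

**Lemma 3.2.** *If $K$ is optional, then on the event that $\varphi_n\le0$ on $\partial K$,*
$$\mathbb E[D(O)\mid\mathcal F_K]\le C(B)\,\sup_{z\notin O}\ n^{-d}\sum_{y\in B\cap\mathbb L_n}g_n^{K^c}(z,y).$$

*Proof.* Add to $K$ the clusters of $\{\varphi_n<0\}$ that meet it, and let $V$ be the complement of the resulting optional set. Conditionally on this set, the field in $V$ is $\varphi_n^V$. All the clusters counted in $D(O)$ lie in $V$.

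Keeping only the loops inside $V\cap O$ decreases the occupation field and leaves only connections within $O$. Applying (2.1) in $V$ and in $V\cap O$, the conditional mean of $D(O)$ is at most
$$n^{-2d}\sum_{x,y\in B\cap\mathbb L_n}\big(g_n^V(x,y)-g_n^{V\cap O}(x,y)\big).$$
Use the strong Markov property at the exit time of $O$, and the bound $g_n^V\le g_n^{K^c}$. ∎

*Proof of Proposition 3.1(a).* Let $t$ be a test functional. Choose a ball $B$ and $s>0$ such that $t(\mu)$ depends only on $\mu|_B$ and vanishes when $\mu(B)<s$. Let $S$ be the sum of $t(\mu_C)$ over the $0$-clusters disjoint from $K$. By Remark 2.3, it suffices to show that
$$I_n=\mathbb Q_n\big[F(Y)\,e^{i\Phi_n(g)}\,e^{-S}\big]$$
converges for every bounded continuous $F$ and every $g\in C_c^\infty$.

*Step 1: localising $K$.* Fix $\varepsilon\in(0,1)$. By (3.1), choose $\eta\le\varepsilon$ so that $K$ is $(9\eta,\varepsilon)$-regular outside a set of $\mathbb Q_n$-measure $\varepsilon$. By compactness, there are finitely many finite sets $K_\beta$, one of them empty, and continuous functions $\rho_\beta\geq0$ of $K$ with two properties:

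- $\sum_\beta\rho_\beta\le1$, with equality when $K\subset B(1/\eta)$;
- $\rho_\beta(K)=0$ unless $K$ is within Hausdorff distance $\eta$ of $K_\beta$.

Fix $\beta$, and for $0\le j\le5$ put
$$O_j=\big\{x:\operatorname{dist}(x,K_\beta)>(8-j)\eta,\ |x|<\eta^{-1}+j\big\}.$$
Choose $\chi,\theta\in C_c^\infty$ with values in $[0,1]$ as follows. The function $\chi$ equals $1$ on $O_0$ and is supported in $O_1$. The function $\theta$ vanishes on $O_1$ and equals $1$ on $O_4\setminus O_2$. Choose $U$ as in Lemma 2.4 with $\overline{O_4}\subset U\subset O_5$. If $\rho_\beta(K)>0$, then $K\cap\overline U=\emptyset$.

*Step 2: a local substitute for $S$.* For $M>0$ let
$$S_\beta=\sum_{C'}t(\chi\mu_{C'}),$$
where $C'$ runs over the components of $\{\varphi_n>M\theta\}\cap\overline{O_3}$, and $\mu_{C'}$ is the restriction of $\Phi_n$ to $C'$. This depends only on the field on $\overline{O_3}$.

Suppose that $\rho_\beta(K)>0$. Every $C'$ lies in a $0$-cluster disjoint from $K$, and every component of $\{\varphi_n>0\}\cap O_0$ lies in some $C'$.

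Consider a $0$-cluster $C$ disjoint from $K$ with $b=\mu_C(B)\ge s$. Let $b_1$ be the largest mass that a component of $C\cap O_0$ has in $B$. Then $b(b-b_1)\le D(O_0)$. So one of the measures $\chi\mu_{C'}$ carries all of $\mu_C|_B$ except a mass of at most $D(O_0)/s$. If $D(O_0)<s^2$, the other $C'\subset C$ contribute nothing to $S_\beta$. Clusters with $\mu_C(B)<s$ contribute to neither sum. Hence
$$|S-S_\beta|\le C(t)\,N\,D(O_0)\qquad\text{when }D(O_0)<s^2,\tag{3.3}$$
where $N$ is the number of sign clusters with $\mu_C(B)\ge s$. By Lemma 2.2(iii), $N$ is tight.

A point outside $O_0$ lies in $K^{9\eta}$ or has norm at least $1/\eta$. So when $K$ is $(9\eta,\varepsilon)$-regular, Lemma 3.2 and (2.3) give $\mathbb E[D(O_0)\mid\mathcal F_K]\le C(B)\varepsilon$. Put
$$W_n^\beta=\sum_\iota w_\iota F(Y_\iota)\rho_\beta(K_\iota),\qquad Z_n^\beta=e^{-S_\beta}.$$
From (3.3) we obtain
$$\limsup_{n\to\infty}\Big|I_n-\sum_\beta\mathbb E\big[Z_n^\beta W_n^\beta e^{i\Phi_n(g)}\big]\Big|\le\delta(\varepsilon),\tag{3.4}$$
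where $\delta(\varepsilon)$ does not depend on $M$ and tends to $0$ with $\varepsilon$.

*Step 3: convergence.* The variable $W_n^\beta$ depends only on the field outside $U$. Since $\mathbf E$ is convergent, $W_n^\beta\rightharpoonup w^\beta$ for some $w^\beta$.

Define $\bar Z_n^\beta$ like $Z_n^\beta$, but with $C'$ running over all $M\theta$-clusters. Since $\theta$ vanishes on the support of $\chi$, Proposition 2.1 gives $\bar Z_n^\beta\rightharpoonup\bar z^\beta$ for some $\bar z^\beta$. Moreover $Z_n^\beta=\bar Z_n^\beta$ unless $\{\varphi_n>M\}$ has a cluster of diameter at least $\eta/2$ that meets $O_3$. By Lemma 2.2(iv),
$$\varepsilon_M:=\max_\beta\limsup_{n\to\infty}\|Z_n^\beta-\bar Z_n^\beta\|_2\longrightarrow0\quad\text{as }M\to\infty .$$

Take any subsequence along which $Z^\beta_n\rightharpoonup z^\beta$ for all $\beta$. Then $\|z^\beta-\bar z^\beta\|_2\le\varepsilon_M$. By Lemma 2.4, the sum in (3.4) converges along this subsequence to $\sum_\beta\mathbb E[z^\beta w^\beta e^{i\Phi(g)}]$. So all limit points of $I_n$ lie within $\delta(\varepsilon)+C(\varepsilon)\varepsilon_M$ of the single number $\sum_\beta\mathbb E[\bar z^\beta w^\beta e^{i\Phi(g)}]$. Let $M\to\infty$ and then $\varepsilon\to0$. ∎

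*Proof of Proposition 3.1(b).* The set $K\cup A$ is optional, and $\varphi_n=0$ on its boundary. For any $r>0$, each of its points lies in $K^r$ or in a $0$-cluster of diameter at least $r$ that meets $K$ and is contained in $A$. Thus (3.1) for $K\cup A$ follows from (3.1) for $K$ and Lemma 2.2(i), (ii). In particular $A$ is tight.

*Step 1: reduction to a mass.* Let $\mu$ be the restriction of $\Phi_n$ to $A\setminus K$, which is a positive measure. Given $\mathcal F_{K\cup A}$, the field off $K\cup A$ is centred. So for every vertex $x\notin K$,
$$\mathbb E[\mu(\{x\})\mid\mathcal F_K]=n^{-d}\,\mathbb E[\varphi_n(x)\mid\mathcal F_K]\le Cn^{-d}.$$
Consider any limit point of the law of $(\Phi_n,Y,A,\mu)$. By (3.1), $|K^\eta|$ is small for small $\eta$, so the last bound gives $\mu(K)=0$ in the limit.

A point of $A$ at a positive distance from $K^1$ lies in a macroscopic $0$-cluster that avoids $K^0$. By Lemma 2.2(ii), the limit therefore satisfies
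$$A=K^1\cup\operatorname{supp}\mu .$$
So it suffices to identify the limiting law of $(\Phi,Y,\mu|_{K^c})$.

*Step 2: an exact identity.* Let $g,g'\ge0$ be in $C_c^\infty$. For $x,y\ge0$ put
$$\Psi(x,y)=1-(1-e^{-x})(1-e^{-x-2y})\in(0,1].$$
We claim that on the event $K\cap\operatorname{supp}g=\emptyset$,
$$\mathbb E\big[e^{-\mu(g)-\Phi_n(g')}\,\big|\,\mathcal F_K\big]=\mathbb E\Big[e^{-\Phi_n(g+g')}\prod_C\Psi\big(\mu_C(g),\mu_C(g')\big)\,\Big|\,\mathcal F_K\Big],\tag{3.5}$$
where the product runs over the clusters of $\{\varphi_n<0\}$ disjoint from $K$.

To see this, condition further on $\mathcal F_{K\cup A}$ and on $|\varphi_n|$. By (F1), the sign clusters $C$ outside $K\cup A$ then have independent uniform signs. The negative ones are exactly those in the product. The field on $K\cup A$ contributes the same factor to both sides, because $g$ vanishes on $K$.

A cluster $C$ outside $K\cup A$, with $x=\mu_C(g)$ and $y=\mu_C(g')$, contributes the factor $\cosh y$ on the left. On the right it contributes
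$$\tfrac12\big(e^{-x-y}+e^{x+y}\Psi(x,y)\big)=\tfrac12\big(e^{-x-y}+e^{y}+e^{-y}-e^{-x-y}\big)=\cosh y .$$
This proves (3.5).

*Step 3: passing to the limit.* Multiply (3.5) by a bounded continuous function of $Y$ that vanishes unless $K\cap\operatorname{supp}g=\emptyset$, and integrate under $\mathbb Q_n$.

Since $\varphi_n\ge0$ on $\partial K$, part (a) with reversed signs shows that the negative clusters disjoint from $K$ converge with their masses, jointly with $(\Phi_n,Y)$. We have $1-\Psi(x,y)\le x(x+2y)$, so by Lemma 2.2(iii) clusters of small diameter have a negligible effect on the product. The product is at most $1$, and $e^{-\Phi_n(g+g')}$ is uniformly integrable. So the right-hand side converges, and therefore so does the left-hand side.

Let $L$ be a finite union of closed dyadic cubes. Let $g\ge0$ range over the test functions supported in $L$, and $g'\ge0$ over all test functions. The limiting Laplace transforms determine the law of $(\Phi,Y,\mu|_{\operatorname{int}L})$ on the event $K\cap L=\emptyset$. Countably many such $L$ exhaust $K^c$. So all limit points give the same law to $(\Phi,Y,\mu|_{K^c})$, and Step 1 completes the proof. ∎
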